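\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\gap}{gap}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{The AKLT model is gapped on every bipartite lattice\\ of degree at most four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the AKLT antiferromagnet has a unique frustration-free state and a spectral gap on every bipartite graph of polynomial growth with degrees at most four. This settles the AKLT conjecture for bipartite lattices in all dimensions. In particular, the spin-2 model on the three-dimensional diamond lattice is gapped. The proof needs neither numerical input nor any symmetry of the graph. Following the bootstrap of Lemm and Lucia, we turn a polynomial gap bound into a constant one by divide and conquer. Both bounds come from a new estimate showing that the removal of a valence bond is a local operation.
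\end{abstract}

\section{Introduction, setup and main result}

\subsection{Introduction}

Affleck, Kennedy, Lieb and Tasaki (AKLT) \cite{AKLT} associated to every bipartite lattice an isotropic, frustration-free antiferromagnet with an explicit ground state. They proved that it is gapped in one dimension. In higher dimensions its behavior depends on the coordination number. The \emph{AKLT conjecture} asserts that the infinite-volume ground state is unique and gapped on regular lattices of degree at most four; see \cite{JNY} for this formulation. Some restriction on the degree is needed: N\'eel order occurs on Cayley trees of degree at least five \cite{FNW}, and Monte Carlo simulations find it on the cubic lattice \cite{PSA}.

Progress has been made one family of lattices at a time. Kennedy, Lieb and Tasaki \cite{KLT} proved uniqueness on the hexagonal lattice and exponential decay of the periodic two-point function on the square lattice. Gaps were first proved on decorated lattices, in which the edges are replaced by spin-1 chains \cite{ALLNY,PW19,LY}. Numerically assisted finite-size criteria then gave the gap on the hexagonal lattice \cite{LSW,PW20}, on other planar lattices of degree three \cite{PW20}, and on two special planar lattices of degree four and the singly decorated diamond lattice \cite{GPW}. Recently, the hexagonal gap was derived from a factorization of boundary states \cite{Kas}, and local topological order was proved for the hexagonal and Lieb lattices \cite{JNY}. The undecorated diamond lattice is left open in \cite{GPW} and the undecorated square lattice in \cite{JNY}.

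We prove the conjecture for \emph{all bipartite lattices in all dimensions}, and more generally for all bipartite graphs of polynomial growth. Two difficulties have to be overcome. First, degree four is marginal. Correlations are carried by walks with weight $1/3$ per step and three continuations per step, so there is no small parameter. Second, a region of a three-dimensional lattice has a two-dimensional boundary, whose free spins could have gapless excitations of their own. This obstructs methods that pass through the gaps of open subsystems.

Our starting point is the work of Lemm and Lucia \cite{LL}. They showed that the gap of a frustration-free system cannot close slowly: a good enough polynomial lower bound improves itself to a constant when it is fed into the divide-and-conquer recursion of Kastoryano and Lucia \cite{KL}, in which the cost of a cut is averaged over many positions. We also prove a polynomial bound first and then improve it by averaging over cuts. The theorem of \cite{LL} cannot be applied directly, because it concerns open subsystems. We therefore cut the valence bonds themselves by a local quantum circuit, so that every piece again has a unique ground state. This circuit takes over the role that the Detectability Lemma has in \cite{LL}. Local circuits of this kind go back to Brand\~ao and Kastoryano \cite{BK}, and our use of local indistinguishability is modeled on \cite{BHM,MZ}.

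The circuit exists because the effect of removing a bond is insensitive to distant boundary conditions (Lemma \ref{lm:bond}). We prove this with a random walk expansion in the tradition of \cite{BFS,KLT} and a correlation decay recursion in the sense of Weitz \cite{Wei}. The square-root change of variables in that recursion, which gains a factor $\ee$, is taken from the work on repulsive gases by Michelen and Perkins \cite{MP}; see also \cite{SSSY}. There are two new steps. One is an approximate Griffiths inequality that holds for arbitrary, possibly frustrating, boundary conditions. The other is a summation over walks which bounds the contraction rate by $9/(4\ee)<1$ on every graph of degree at most four.

\subsection{Assumptions on the graph and the Hamiltonian}

All graphs are simple. We write $B(x,r)$ for the closed ball of radius $r$ in the graph distance and $X^r=\bigcup_{x\in X}B(x,r)$. Fix $K,D\geq 1$.

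\begin{assum}[Assumption on the graph]\label{assum:graph}
The graph is bipartite, every vertex has degree at most four, and
\[
|B(x,r)|\leq K r^D\qquad\text{for all vertices $x$ and all } r\geq 1.
\]
\end{assum}

The growth bound holds, for suitable $K$ and $D$, for every periodic lattice in a Euclidean space. It passes to subgraphs and to periodic quotients. Examples satisfying Assumption \ref{assum:graph} are the diamond, lonsdaleite, square and hexagonal lattices, and arbitrary dilutions of them.

Let $\Gamma$ satisfy Assumption \ref{assum:graph}. Each vertex $x$ carries a spin $S_x=\deg(x)/2$. For an edge $xy$, let $h_{xy}$ be the projection onto total spin $S_x+S_y$. The \emph{AKLT Hamiltonian} is
\[
H_\Gamma=\sum_{xy\in E(\Gamma)}h_{xy}.
\]
For finite $\Gamma$, we write $\gap(H_\Gamma)$ for its smallest non-zero eigenvalue. For infinite $\Gamma$ the sum is formal, but $[H_\Gamma,A]$ is defined for every local observable $A$. A state $\omega$ is \emph{frustration-free} if $\omega(h_{xy})=0$ for all edges.

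\subsection{Main result}

\begin{thm}[Main result]\label{thm:main}
There exists $\gamma=\gamma(K,D)>0$ such that the following holds for every graph $\Gamma$ satisfying Assumption \ref{assum:graph}.
\begin{itemize}
\item[(i)] If $\Gamma$ is finite, then $\ker H_\Gamma$ is one-dimensional and $\gap(H_\Gamma)\geq\gamma$.
\item[(ii)] If $\Gamma$ is infinite, then there is exactly one frustration-free state $\omega$, and
\begin{equation}\label{eq:GNS}
\omega(A^*[H_\Gamma,A])\geq\gamma\left(\omega(A^*A)-|\omega(A)|^2\right)
\end{equation}
for every local observable $A$.
\end{itemize}
\end{thm}

Inequality \eqref{eq:GNS} says that the GNS Hamiltonian of $\omega$ has a simple ground state and a gap of at least $\gamma$. In particular, the spin-2 AKLT model on the diamond lattice is gapped, both in infinite volume and uniformly on periodic boxes. Its connected correlations therefore decay exponentially \cite{HK,NS}.

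\begin{rmk}
We comment on the scope. Part (i) covers bipartite periodic boxes, and also finite regions of any shape in which the boundary spins are reduced to match their degree. It makes no claim about open regions with unreduced boundary spins. Uniqueness in part (ii) refers to frustration-free states. Bipartiteness makes the weights of the walks positive, and our proof does not apply without it. We make no attempt to compute $\gamma$.
\end{rmk}

\section{Proof strategy}

Let $\cC$ be the class of \emph{finite} graphs satisfying Assumption \ref{assum:graph}. It is closed under taking subgraphs. For a set $M$ of edges, $G-M$ is the graph $G$ with these edges deleted.

Constants $C,c>0$ depend only on $K$ and $D$. We write $\eps_r$ for a bound of the form
\[
\eps_r=C\ee^{-c\sqrt r},
\]
where $C$ and $c$ may change from one occurrence to the next. Thus $\sqrt{\eps_r}$, and $\eps_r$ times a fixed power of $r$, are again of the form $\eps_r$.

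\subsection{Reduction to a common Hilbert space}\label{ssect:poly}

We use the polynomial representation of \cite{AAH,KLT}. Spin $k/2$ is realized on the homogeneous polynomials of degree $k$ in two variables $(u,v)$, with the inner product of $L^2(S^3)$, where $S^3\subset\mathbb C^2$ carries the uniform probability measure. The kernel of $h_{xy}$ consists of the polynomials divisible by
\[
s_{xy}=u_xv_y-v_xu_y .
\]
Deleting an edge changes two spins. To compare different graphs on a vertex set $V$, we let $\cK_x\subset L^2(S^3)$ be the space of \emph{all} polynomials in $(u_x,v_x)$ of degree at most four, and we set $\cK_X=\bigotimes_{x\in X}\cK_x$. Different degrees are orthogonal.

Let $G=(V,E)\in\cC$ and $X\subset V$. Let $P^G_X$ be the projection in $\cK_V$ onto the polynomials that are homogeneous of degree $\deg_G(x)$ at each $x\in X$ and divisible by $s_e$ for each edge $e\subset X$. It is supported on $X$ and depends only on the edges that meet $X$. We set $Q^G_X=1-P^G_X$, which is increasing in $X$.

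The $s_e$ are distinct irreducible polynomials, so divisibility by each of them implies divisibility by their product. Counting degrees shows that $P_V^G$ has rank one. Its range is spanned by the unit vector
\[
\Psi_G\propto\prod_{e\in E}s_e .
\]
We will work with the coarse-grained Hamiltonians
\[
\cE^G_\ell=\sum_{x\in V}Q^G_{B(x,\ell)},\qquad \ell\geq 1 ,
\]
and we omit the superscript when the graph is clear.

Norms of polynomials are classical partition functions. Let $\Omega_x\in S^2$ be the image of $(u_x,v_x)$ under the Hopf map, with the sign reversed on one of the two color classes. Then $|s_{xy}|^2=\frac12(1+\Omega_x\cdot\Omega_y)$. A \emph{weight} is a continuous function $F\geq 0$ on $(S^2)^V$ that does not vanish identically. Define
\[
Z_F(G)=\int F\prod_{xy\in E}(1+\Omega_x\cdot\Omega_y)\,d\Omega>0,
\]
where $d\Omega$ is the uniform probability measure. For a non-zero polynomial $f$, let $[f]$ be the weight obtained by averaging $|f|^2$ over the Hopf fibers. Then
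\begin{equation}\label{eq:norm}
\Big\|f\prod_{e\in E}s_e\Big\|^2=2^{-|E|}Z_{[f]}(G).
\end{equation}
If $f$ and $g$ depend on disjoint sets of vertices, then $[fg]=[f][g]$.

\subsection{Cutting valence bonds}

The main estimate of this paper is the following.

\begin{lm}[Bond removal]\label{lm:bond}
Let $G\in\cC$, let $e_0=oo'$ be an edge, and let $r\geq 1$. If the weight $F$ does not depend on the spins in $B(o,r)$, then
\[
\left|\log\frac{Z_F(G)}{Z_F(G-e_0)}-\log\frac{Z_1(G)}{Z_1(G-e_0)}\right|\leq\eps_r .
\]
\end{lm}

Its proof occupies Section \ref{sec:bond}. In the rest of this section we deduce Theorem \ref{thm:main} from it. We begin with two quantum consequences. The first is a form of local topological order.

\begin{cor}\label{cor:local}
Let $G=(V,E)\in\cC$ and let $r\geq 6$ be an integer.
\begin{itemize}
\item[(a)] If $A$ is supported on $X$ and $\psi$ is a unit vector in the range of $P_{X^r}$, then
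\[
\ee^{-|X|\eps_r}\|A\Psi_G\|\leq\|A\psi\|\leq \ee^{|X|\eps_r}\|A\Psi_G\|.
\]
\item[(b)] For every edge $e_0=oo'$ there is a unitary $U$, supported on $B(o,r+1)$, such that
\[
\|U\Psi_G-\Psi_{G-e_0}\|\leq\eps_r .
\]
\end{itemize}
\end{cor}

\begin{proof}
(a) Write $\psi=\phi\prod_{e\subset X^r}s_e$. By counting degrees, $\phi$ does not depend on the variables in $X^{r-1}$. Let $f_A=A\prod_{e\cap X\neq\emptyset}s_e$, which depends only on the variables in $X^1$. Let $G_1$ be the graph on $V$ whose edges are those contained in $X^r\setminus X$. Then
\[
A\psi=f_A\,\phi\prod_{e\in E(G_1)}s_e .
\]
If $f_A=0$, this gives $A\psi=0$ and likewise $A\Psi_G=0$. So assume $f_A\neq0$.

Put $m=\lfloor r/2\rfloor$ and let $M$ be the set of edges leaving $X^m$. Then $|M|\leq 4Kr^D|X|$. Each edge of $M$ has an endpoint $o$ at distance $m$ from $X$, and $F=[f_A][\phi]$ does not depend on the spins in $B(o,m-2)$. Removing the edges of $M$ one by one and using Lemma \ref{lm:bond}, we find that
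\[
Z_F(G_1)\qquad\text{and}\qquad \frac{Z_1(G_1)}{Z_1(G_1-M)}\,Z_F(G_1-M)
\]
agree up to a factor $\ee^{|X|\eps_r}$. Moreover, $Z_F(G_1-M)=I(A)I'(\phi)$, where $I(A)$ is an integral over the spins in $X^m$ and $I'(\phi)$ is an integral over the other spins. By \eqref{eq:norm}, $\|A\psi\|^2/\|\psi\|^2$ thus equals $I(A)/I(1)$ up to a factor $\ee^{|X|\eps_r}$. This number does not depend on $\psi$, and $\Psi_G$ is an admissible choice of $\psi$.

(b) Let $Y=B(o,r+1)$ and let $G_1$ be the graph on $V$ whose edges are those contained in $Y$. For $A$ supported on $V\setminus Y$, let $f_A=A\prod_{e\not\subset Y}s_e$. It does not depend on the variables in $B(o,r)$. If $f_A=0$, then $A$ annihilates both $\Psi_G$ and $\Psi_{G-e_0}$. Otherwise, \eqref{eq:norm} and Lemma \ref{lm:bond} give
\[
\frac{\|A\Psi_G\|^2}{\|A\Psi_{G-e_0}\|^2}
=\frac{Z_{[f_A]}(G_1)}{Z_{[f_A]}(G_1-e_0)}\cdot\frac{Z_{[f_1]}(G_1-e_0)}{Z_{[f_1]}(G_1)}\geq \ee^{-2\eps_r}.
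\]
Hence the reduced density matrices $\rho,\rho'$ of $\Psi_G,\Psi_{G-e_0}$ on $V\setminus Y$ satisfy $\rho\geq \ee^{-2\eps_r}\rho'$. By operator monotonicity of the square root, their fidelity $\operatorname{tr}(\sqrt{\rho'}\rho\sqrt{\rho'})^{1/2}$ is at least $\ee^{-\eps_r}$. By Uhlmann's theorem \cite{Uhl}, the fidelity is the maximum of $\operatorname{Re}\langle\Psi_{G-e_0},U\Psi_G\rangle$ over unitaries $U$ on $\cK_Y$. The claim follows.
\end{proof}

We will use twice that any two projections $A$ and $P$ satisfy
\begin{equation}\label{eq:twoproj}
A\leq 2(1-P)+2\|AP\|^2 .
\end{equation}
This follows by squaring $\|A\chi\|\leq\|(1-P)\chi\|+\|AP\|\|\chi\|$.

The next proposition removes many bonds at once. Let
\[
R=R_r=\left\lceil 4K(2r+2)^{D}\right\rceil(2r+2).
\]

\begin{prop}[Cutting circuit]\label{prop:circuit}
Let $G=(V,E)\in\cC$, let $M\subset E$, and let $r$ be a sufficiently large integer, depending only on $K$ and $D$. There is a unitary $W$ with the following properties, where distances are taken in $G$.
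\begin{itemize}
\item[(i)] $\|W\Psi_G-\Psi_{G-M}\|\leq|M|\eps_r$.
\item[(ii)] $W$ is supported within distance $R$ of the endpoints of $M$. If $A$ is supported on $X$, then $W^*AW$ and $WAW^*$ are supported on $X^R$.
\item[(iii)] If $A$ is a projection supported on $B(x,R)$ and $A\Psi_{G-M}=0$, then
\[
W^*AW\leq 2Q^G_{B(x,3R)}+|M|^2\eps_r .
\]
\end{itemize}
\end{prop}

\begin{proof}
Choose an endpoint $o_e$ of each $e\in M$. Color $M$ greedily, with at most $4K(2r+2)^D$ colors, so that the chosen endpoints of two edges of equal color are at distance greater than $2r+2$. Delete the edges one by one, in order of their colors. For each deletion take the unitary of Corollary \ref{cor:local}(b) for the current subgraph, and let $W$ be the ordered product of these unitaries. The triangle inequality gives (i). Unitaries of equal color have disjoint supports of diameter at most $2r+2$, which gives (ii).

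For (iii), the projection $A'=W^*AW$ is supported on $X=B(x,2R)$, and $\|A'\Psi_G\|\leq|M|\eps_r$ by (i). We have $X^r\subset B(x,3R)$, and $|X|\eps_r\leq1$ for large $r$. Hence Corollary \ref{cor:local}(a) yields $\|A'P_{B(x,3R)}\|\leq \ee|M|\eps_r$. Now apply \eqref{eq:twoproj}.
\end{proof}

\subsection{A polynomial bound}

The following statement replaces the polynomial bound on the gaps of open subsystems that is the input in \cite{LL}.

\begin{prop}\label{prop:poly}
There is $\ell_0=\ell_0(K,D)\geq1$ such that, for all $G\in\cC$ and $\ell\geq1$,
\[
\cE_\ell\leq\ell^{D+1}\cE_{\ell_0}.
\]
\end{prop}

\begin{proof}
Let $\ell$ be large and $r=\lceil\log^3\ell\rceil$. Then $R$ is at most a power of $\log \ell$, so $3R\leq\ell$, and $\eps_r$ decays faster than every power of $\ell$.

Fix $x$. Let $Y=B(x,2\ell)$, let $M$ be the set of edges meeting $Y$, and let $W$ be given by Proposition \ref{prop:circuit}. The vertices of $Y$ are isolated in $G'=G-M$. Therefore $P^{G'}_Y=\prod_{y\in Y}P^{G'}_{\{y\}}$ has rank one on $\cK_Y$.

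The projection $A=WQ^G_{B(x,\ell)}W^*$ is supported on $Y$. Thus $\|AP_Y^{G'}\|=\|A\Psi_{G'}\|\leq|M|\eps_r$, and \eqref{eq:twoproj} gives
\[
A\leq2\sum_{y\in Y}Q^{G'}_{\{y\}}+|M|^2\eps_r .
\]
Conjugating back and using Proposition \ref{prop:circuit}(iii), we obtain
\[
Q^G_{B(x,\ell)}\leq4\sum_{y\in Y}Q^G_{B(y,3R)}+\delta_\ell ,
\]
where $\delta_\ell\to0$ as $\ell\to\infty$, uniformly in $G$ and $x$. Each projection here is dominated by $Q^G_{B(x,3\ell)}$. Multiplying by the latter from both sides replaces $\delta_\ell$ with $\delta_\ell Q^G_{B(x,3\ell)}$. We sum over $x$ and get
\begin{equation}\label{eq:selfbound}
\cE_\ell\leq4K(2\ell)^D\cE_{3R}+\delta_\ell\,\cE_{3\ell}.
\end{equation}

For a vector $\chi$, let $m=\sup_{\ell\geq1}\ell^{-D-1}\langle\chi,\cE_\ell\chi\rangle$, which is finite. By \eqref{eq:selfbound}, there is $\ell_0(K,D)$ such that for $\ell>\ell_0$,
\[
\ell^{-D-1}\langle\chi,\cE_\ell\chi\rangle\leq\left(\frac{4K2^D(3R)^{D+1}}{\ell}+3^{D+1}\delta_\ell\right)m\leq\frac m2 .
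\]
The supremum can therefore be restricted to $\ell\leq\ell_0$, and so $m\leq\langle\chi,\cE_{\ell_0}\chi\rangle$.
\end{proof}

\subsection{Divide and conquer}

For $N\geq1$, let $\gamma_N$ be the largest number such that
\[
\cE^G_{\ell_0}\geq\gamma_NQ^G_V\qquad\text{for all } G=(V,E)\in\cC\text{ with }|V|\leq N .
\]
It is non-increasing in $N$. Every connected component of such a graph is a ball of radius $N$. Hence $Q_V\leq\cE_N$, and Proposition \ref{prop:poly} gives
\begin{equation}\label{eq:apriori}
\gamma_N\geq N^{-D-1}.
\end{equation}

In \cite{KL,LL}, one averages over parallel cuts of a rectangle. On a general graph we use the random partition of Miller, Peng and Xu \cite{MPX} instead. We include the short proof.

\begin{lm}\label{lm:partition}
Let $N$ be sufficiently large and $\beta=N^{-1/(4D)}$. For every $G\in\cC$ with at most $N$ vertices, there is a random partition of the vertices into clusters of size at most $\sqrt N$ such that, for all $x$ and $\ell$,
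\[
\mathbb P\big(B(x,\ell)\text{ meets more than one cluster}\big)\leq4\beta\ell .
\]
\end{lm}

\begin{proof}
Let $(t_z)_{z\in V}$ be independent exponential variables of rate $\beta$. Assign $x$ to the vertex $z$ that maximizes $t_z-d(x,z)$. If the maximum exceeds all other values by more than $2\ell$, then all of $B(x,\ell)$ is assigned to $z$. By lack of memory, this has probability at least $\ee^{-2\beta\ell}\geq1-2\beta\ell$.

The cluster of $z$ lies in $B(z,t_z)$. We condition on the event $\max_zt_z\leq2\beta^{-1}\log N$, whose probability is at least $1-1/N\geq1/2$. The clusters then have size at most $K(2\log N)^DN^{1/4}\leq\sqrt N$.
\end{proof}

\begin{prop}[Gap recursion]\label{prop:recursion}
For all sufficiently large $N$, with $\eta_N=N^{-1/(8D)}$,
\[
\gamma_N\geq\frac{1-\eta_N}{1+\eta_N}\,\gamma_{\sqrt N}.
\]
\end{prop}

\begin{proof}
Let $G=(V,E)\in\cC$ with $|V|\leq N$, and let $r=\lceil\log^3N\rceil$. We may assume $R\geq\ell_0$. Take a partition from Lemma \ref{lm:partition}. Let $M$ be the set of edges between different clusters, so that $|M|\leq2N$. Let $G'=G-M$ and let $W$ be given by Proposition \ref{prop:circuit}.

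The vector $\Psi_{G'}$ is a tensor product over the clusters $Y$, and each cluster induces a graph in $\cC$. Therefore
\[
\gamma_{\sqrt N}\,Q^{G'}_V\leq\gamma_{\sqrt N}\sum_YQ^{G'}_Y\leq\cE^{G'}_{\ell_0}.
\]
We conjugate this inequality by $W$. On the left, Proposition \ref{prop:circuit}(i) gives $W^*Q_V^{G'}W\geq Q^G_V-N\eps_r$.

On the right, call $x$ \emph{bad} if the ball $B(x,3R)$ of $G$ meets more than one cluster. If $x$ is not bad, then its term in $\cE^{G'}_{\ell_0}$ equals its term in $\cE^G_{\ell_0}$ and commutes with $W$. If $x$ is bad, we use Proposition \ref{prop:circuit}(iii). This yields
\[
\gamma_{\sqrt N}\left(Q^G_V-N\eps_r\right)\leq\cE^G_{\ell_0}+2\sum_{x\text{ bad}}Q^G_{B(x,3R)}+N^3\eps_r .
\]
Now average over the partition. Each vertex is bad with probability at most $12\beta R$. By Proposition \ref{prop:poly} and \eqref{eq:apriori},
\[
\gamma_{\sqrt N}\left(Q^G_V-N^{D+4}\eps_r\right)\leq\left(1+24\beta R\,(3R)^{D+1}\right)\cE^G_{\ell_0}.
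\]
For large $N$, both $N^{D+4}\eps_r$ and $24\beta R(3R)^{D+1}$ are at most $\eta_N$. Multiplying by $Q_V^G$ from both sides finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} assuming Lemma \ref{lm:bond}}

Fix a large $N_0$ and let $N_j=N_0^{2^j}$. Proposition \ref{prop:recursion} and \eqref{eq:apriori} give
\[
\gamma_\infty:=\inf_N\gamma_N\geq N_0^{-D-1}\prod_{j\geq1}\frac{1-\eta_{N_j}}{1+\eta_{N_j}}>0 .
\]

\emph{Part (i).} The physical Hilbert space of $G\in\cC$ is the subspace of $\cK_V$ with degree $\deg_G(x)$ at every $x$. On this subspace, $H_X=\sum_{e\subset X}h_e$ has the same kernel as $Q_X$. In particular, $\ker H_G=\mathbb C\Psi_G$. As $X$ ranges over the balls of radius $\ell_0$ in graphs of $\cC$, only finitely many operators $H_X$ occur, up to relabeling the vertices. Hence $H_X\geq cQ_X$ for all of them. An edge lies in at most $K\ell_0^D$ such balls, so
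\[
H_G\geq\frac{c}{K\ell_0^D}\,\cE_{\ell_0}\geq\gamma\,Q_V,\qquad\gamma:=\frac{c\,\gamma_\infty}{K\ell_0^D}.
\]

\emph{Part (ii).} Let $G$ run through finite induced subgraphs that exhaust $\Gamma$. Each fixed vertex eventually has the same degree in $G$ as in $\Gamma$. Every limit point of the states $\langle\Psi_G,\cdot\,\Psi_G\rangle$ is frustration-free, which proves existence.

Let $\omega$ be any frustration-free state and let $A$ be supported on a finite set $X$. If $G$ contains $X^{r+1}$, the restriction of $\omega$ to $X^r$ is a mixture of vectors in the range of $P^G_{X^r}$. By Corollary \ref{cor:local}(a), $\omega(A^*A)$ and $\|A\Psi_G\|^2$ agree up to a factor $\ee^{|X|\eps_r}$. Letting $r\to\infty$ shows that $\omega$ is the limit of the states $\langle\Psi_G,\cdot\,\Psi_G\rangle$, so it is unique. Finally, part (i) gives
\[
\langle\Psi_G,A^*[H_G,A]\Psi_G\rangle=\langle A\Psi_G,H_GA\Psi_G\rangle\geq\gamma\left(\|A\Psi_G\|^2-|\langle\Psi_G,A\Psi_G\rangle|^2\right),
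\]
and \eqref{eq:GNS} follows in the limit. \qed

\section{The bond removal estimate}\label{sec:bond}

We now prove Lemma \ref{lm:bond}. We expand spin correlations in walks, and each step of a walk weakens the couplings at one vertex. We show that weakening couplings essentially never increases the partition function, whatever the weight $F$. We then derive a closed recursion for the free energy cost of a step and show that it is a contraction.

\subsection{Counting trails}

A \emph{trail} is a path $\pi=(\pi_0,\dots,\pi_m)$ that uses no edge twice. Its length is $|\pi|=m$, and we write $\pi[0,k]=(\pi_0,\dots,\pi_k)$.

\begin{lm}\label{lm:trails}
There is $\theta=\theta(K,D)\in(0,1)$ such that the following holds for every $G\in\cC$ and every vertex $x$ of degree at most three.
\begin{itemize}
\item[(a)] At most $C(3\theta)^m$ trails of length $m$ start at $x$.
\item[(b)] For $y\neq x$, the trails from $x$ that end at their first visit to $y$ satisfy $\sum_\pi3^{-|\pi|}\leq1$.
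\item[(c)] If all vertices of a set $X$ have degree at most two, then the trails of positive length from $x$ to $X$ satisfy $\sum_\pi3^{-|\pi|}\leq3/2$.
\end{itemize}
\end{lm}

\begin{proof}
(a) Let $T_m$ be the maximal number of such trails over all $G$ and $x$. Deleting the edges already used shows that $T_{m+m'}\leq T_mT_{m'}$, and $T_1\leq3$. It suffices to find one $m$ with $T_m<3^m$.

Choose $k$ with $3^k>Kk^D$, and suppose that $3^{2k+1}$ trails of length $2k+1$ start at $x$. Then every trail from $x$ of length at most $2k$ has three extensions. No such trail revisits a vertex, since that would leave at most one extension. By induction on the length, every non-backtracking path from $x$ of length at most $2k$ is self-avoiding.

Two of the $3^k$ trails of length $k$ have the same endpoint. Remove their common final segment, follow the first, and return along the second. This is a non-backtracking path of positive length at most $2k$ from $x$ to itself, a contradiction.

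(b), (c) Consider a random trail from $x$ that follows each unused edge at its current position with probability $1/3$ and dies with the remaining probability. It begins with $\pi$ with probability $3^{-|\pi|}$. The sum in (b) is the probability of hitting $y$. The sum in (c) is the expected number of visits to $X$ at positive times. After each such visit, the trail survives the next step with probability at most $1/3$. The expectation is thus at most $\sum_{j\geq0}3^{-j}=3/2$.
\end{proof}

\subsection{Random walk expansion}

For the rest of the paper, fix $G=(V,E)$, $e_0=oo'$, $r$ and $F$ as in Lemma \ref{lm:bond}. For couplings $J\in[0,1]^E$ and a function $f$ of the spins, define
\[
Z(J;f)=\int fF\prod_{xy\in E}(1+J_{xy}\,\Omega_x\cdot\Omega_y)\,d\Omega,\qquad Z(J)=Z(J;1)>0 .
\]
The integral $\int_{S^2}\prod_{i=1}^4(1+b_i\cdot\Omega)\,d\Omega$ is continuous and positive on the compact set where all $|b_i|\leq1$. Hence there is an absolute constant $C_0>1$ such that
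\begin{equation}\label{eq:C0}
Z(J')\leq C_0Z(J)\quad\text{if $J'$ and $J$ differ only on the edges at one vertex of $B(o,r)$.}
\end{equation}
This proves Lemma \ref{lm:bond} for bounded $r$. From now on $r$ is large, and we set $n=\lfloor\sqrt r\rfloor$.

The second and fourth moments of the uniform measure on $S^2$ give
\begin{align}
\int\prod_{i=1}^3(1+b_i\cdot\Omega)\,d\Omega&=1+\frac13\sum_{i<j}b_i\cdot b_j,\label{eq:int1}\\
\int(b_0\cdot\Omega)\prod_{i=1}^3(1+b_i\cdot\Omega)\,d\Omega&=\frac13\sum_{i=1}^3(b_0\cdot b_i)\Big(1+\frac15\,b_j\cdot b_k\Big),\label{eq:int2}
\end{align}
where $\{i,j,k\}=\{1,2,3\}$ in the second line. By \eqref{eq:int1},
\begin{equation}\label{eq:int3}
1+\frac15\,b_j\cdot b_k=\int\Big(1+\sqrt{3/5}\,b_j\cdot\Omega\Big)\Big(1+\sqrt{3/5}\,b_k\cdot\Omega\Big)d\Omega .
\end{equation}

For a step from $x$ to a neighbor $z$, let $T_{xz}J$ be obtained from $J$ by setting $J_{xz}$ to zero and multiplying the other couplings at $x$ by $\sqrt{3/5}$. For a trail $\pi$, let $T_\pi$ be the composition of these maps over its steps, and let
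\[
w_J(\pi)=\prod_{k=0}^{|\pi|-1}\frac13\big(T_{\pi[0,k]}J\big)_{\pi_k\pi_{k+1}}\in\big[0,3^{-|\pi|}\big].
\]
This vanishes unless $\pi$ lies in the subgraph of edges with non-zero coupling. We call $x$ \emph{reduced} for $J$ if its degree in this subgraph is at most three. Let $\Pi(x,y)$ be the set of trails from $x$ of length at most $n$ that end at their first visit to $y$. If $x$ is reduced and $y\neq x$, Lemma \ref{lm:trails} gives
\begin{equation}\label{eq:weights}
\sum_{\pi\in\Pi(x,y)}w_J(\pi)\leq1,\qquad\sum_{\pi_0=x,\ |\pi|=n}w_J(\pi)\leq C\theta^n .
\end{equation}

\begin{lm}\label{lm:walk}
Let $x$ be reduced for $J$, let $y\neq x$, and suppose that $B(x,n)\subset B(o,r)$. Then
\[
\Big|Z(J;\Omega_x\cdot\Omega_y)-\sum_{\pi\in\Pi(x,y)}w_J(\pi)Z(T_\pi J)\Big|\leq\sum_{\pi_0=x,\ |\pi|=n}w_J(\pi)Z(T_\pi J).
\]
\end{lm}

\begin{proof}
Integrate over $\Omega_x$ using \eqref{eq:int2} with $b_0=\Omega_y$. The $b_i$ are the non-zero vectors among $J_{xz}\Omega_z$, $z\sim x$, padded with zeros. By \eqref{eq:int3},
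\[
Z(J;\Omega_x\cdot\Omega_y)=\sum_{z\sim x}\frac{J_{xz}}3\,Z(T_{xz}J;\Omega_z\cdot\Omega_y).
\]
The vertex $z$ is reduced for $T_{xz}J$, so we can iterate. We stop when the trail reaches $y$, where $\Omega_y\cdot\Omega_y=1$, or when it has length $n$. In the second case we use $|\Omega_z\cdot\Omega_y|\leq1$.
\end{proof}

\subsection{An approximate Griffiths inequality}

The weight $F$ may frustrate the system, so $Z(J)$ need not increase with $J$. The next lemma shows that it nearly does, far from the spins on which $F$ depends. Let $E_t$ be the set of edges contained in $B(o,t)$.

\begin{lm}\label{lm:mono}
If $0\leq J'\leq J\leq 1$ and $J'=J$ outside $E_{r/2}$, then $Z(J')\leq \ee^{\eps_r}Z(J)$.
\end{lm}

\begin{proof}
Fix $J$. For $M\subset E_r$, define
\[
\Phi(M)=\sup\big\{Z(J')/Z(J)\,:\,0\leq J'\leq J,\ J'=J\text{ outside }M\big\}.
\]
Then $\Phi$ is increasing in $M$, and $1\leq\Phi(M)\leq C_0^{|M|}$ by \eqref{eq:C0}. Fix $t$ with $t+n\leq r$, and let $\delta=C\theta^n$ be the bound in \eqref{eq:weights}.

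Let $e=xy\in M\cap E_t$ and let $J'$ be admissible for $M$. Let $J^0$ and $J''$ be obtained from $J'$ by changing the coupling of $e$ to $0$ and to $J_e$, respectively. Since $Z$ is affine in each coupling,
\[
Z(J')=Z(J'')-(J_e-J'_e)\,Z(J^0;\Omega_x\cdot\Omega_y).
\]
We apply Lemma \ref{lm:walk} to the last factor. The trails in $\Pi(x,y)$ have non-negative contributions and can be dropped, so
\[
Z(J')\leq Z(J'')+\sum_{\pi_0=x,\ |\pi|=n}w_{J^0}(\pi)Z(T_\pi J^0).
\]
The couplings $T_\pi J^0$ differ from $J'$ only on the edges at $\pi_0,\dots,\pi_{n-1}$, and $e$ is one of these. Therefore
\begin{equation}\label{eq:peel}
\Phi(M)\leq\Phi(M\setminus\{e\})+\delta\max_{L\subset E_{t+n},\ |L|\leq4n}\Phi\big((M\setminus\{e\})\cup L\big).
\end{equation}

Let $\Phi_j$ be the maximum of $\Phi(L)$ over $L\subset E_{t+n}$ with $|L|\leq4nj$. By \eqref{eq:peel} and induction on $|M|$, for every $M\subset E_t$ and every such $L$,
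\[
\Phi(M\cup L)\leq\sum_{k=0}^{|M|}\binom{|M|}{k}\delta^k\,\Phi_{j+k}.
\]
We have two bounds on $\Phi_k$, namely $C_0^{4nk}$ and $\Phi(E_{t+n})$, and we interpolate between them. Choose $\alpha\in(0,1)$ with $C_0^{4\alpha}\leq\theta^{-1/2}$. Then $\Phi_k\leq\theta^{-nk/2}\,\Phi(E_{t+n})^{1-\alpha}$. Taking $M=E_t$ and $j=0$ gives
\[
\Phi(E_t)\leq\big(1+C\theta^{n/2}\big)^{|E_t|}\,\Phi(E_{t+n})^{1-\alpha}.
\]
Since $|E_r|\leq2Kr^D$, this implies
\[
\log\Phi(E_t)\leq\eps_r+(1-\alpha)\log\Phi(E_{t+n}).
\]
We iterate $\lfloor r/(2n)\rfloor$ times, starting at $t=r/2$, and finish with $\log\Phi(E_r)\leq Cr^D$. The result is $\log\Phi(E_{r/2})\leq\eps_r$.
\end{proof}

For $x\in B(o,r)$ and $z\sim x$, define the cost of a step, and the square root of its positive part, by
\[
a(J,x,z)=\log\frac{Z(J)}{Z(T_{xz}J)},\qquad\xi(J,x,z)=\sqrt{\max\{a(J,x,z),0\}} .
\]
By \eqref{eq:C0}, $\xi^2\leq\log C_0$. By Lemma \ref{lm:mono}, $a\geq-\eps_r$ if $x\in B(o,r/2-1)$. The ratio $Z(T_\pi J)/Z(J)$ is the telescoping product of the factors $\ee^{-a}$ along $\pi$. Combining Lemmas \ref{lm:walk} and \ref{lm:mono} with \eqref{eq:weights}, we obtain the following. If $x\in B(o,r/3)$ is reduced for $J$ and $y\neq x$, then
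\begin{equation}\label{eq:twopoint}
\frac{Z(J;\Omega_x\cdot\Omega_y)}{Z(J)}=\sum_{\pi\in\Pi(x,y)}w_J(\pi)\exp\Big(-\sum_{k=0}^{|\pi|-1}\xi\big(T_{\pi[0,k]}J,\pi_k,\pi_{k+1}\big)^2\Big)+O(\eps_r).
\end{equation}

\subsection{Contraction of the recursion}

Everything above applies to the given weight $F$ and also to the constant weight $1$. We write $\xi_F$ and $\xi_1$ for the two versions of $\xi$. The numbers $w_J(\pi)$ are the same for both.

Let $\mathcal T$ be the set of trails in $G-e_0$ that start at $o$ and have length at most $r$, including the trail of length zero. For $\tau\in\mathcal T$, let $G_\tau$ be the graph obtained from $G-e_0$ by deleting the edges of $\tau$. The endpoint $x$ of $\tau$ has degree at most three in $G_\tau$. Define
\[
\Delta(\tau)=\sup_{J,z}\big(\xi_F(J,x,z)-\xi_1(J,x,z)\big)^2\leq\log C_0 .
\]
Here $J\in[0,1]^E$ vanishes outside the edges of $G_\tau$, and $z$ is a neighbor of $x$ in $G_\tau$. We set $\Delta(\tau)=0$ if there is no such neighbor.

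\begin{lm}\label{lm:step}
Let $\tau\in\mathcal T$ have endpoint $x$ and length at most $r/4$. Then
\begin{equation}\label{eq:step}
\Delta(\tau)\leq\frac{1.1}{6\ee}\sum_\pi3^{-|\pi|}\sum_{k=0}^{|\pi|-1}\Delta\big(\tau\,\pi[0,k]\big)+\eps_r .
\end{equation}
The sum runs over the oriented trails $\pi$ in $G_\tau$ of length at most $n$ that avoid $x$ and join two distinct neighbors of $x$ in $G_\tau$. The trail $\tau\,\pi[0,k]$ consists of $\tau$, the step from $x$ to $\pi_0$, and $\pi[0,k]$.
\end{lm}

\begin{proof}
Fix $J$ and $z$ as in the definition of $\Delta(\tau)$. Let $y_1=z,y_2,y_3$ be the neighbors of $x$ in $G_\tau$. If there are fewer than three, all terms below that involve a missing neighbor are zero. Let $J^x$ be $J$ with all couplings at $x$ set to zero, and let
\[
c_{ij}=J_{xy_i}J_{xy_j}\frac{Z(J^x;\Omega_{y_i}\cdot\Omega_{y_j})}{Z(J^x)} .
\]
Integrating over $\Omega_x$ with \eqref{eq:int1} and \eqref{eq:int3} gives $a(J,x,z)=g(c_{12},c_{13},c_{23})$, where
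\[
g(c)=\log(1+p)-\log(1+q),\qquad p=\frac{c_{12}+c_{13}+c_{23}}3,\quad q=\frac{c_{23}}5 .
\]
The function $g$ is smooth near $[0,1]^3$. On this cube it satisfies
\begin{equation}\label{eq:g}
0\leq\partial_{ij}g\leq\frac13,\qquad 0\leq\sum_{i<j}c_{ij}\,\partial_{ij}g\leq g .
\end{equation}
Indeed, $\partial_{12}g=\partial_{13}g=(3+3p)^{-1}$ and $\partial_{23}g=(3+3p)^{-1}-(5+c_{23})^{-1}$, and the latter is non-negative because $c_{12}+c_{13}\leq2$. Since $p\geq q\geq0$, the sum in \eqref{eq:g} equals
\[
\frac{p-q}{(1+p)(1+q)}\leq\frac{p-q}{1+p}\leq\log\frac{1+p}{1+q}.
\]

Each $y_i$ is reduced for $J^x$. We can thus expand $c_{ij}$ by \eqref{eq:twopoint}, starting from $y_i$ or from $y_j$, and we take the average of the two expansions. For a family $\zeta=(\zeta_{\pi,k})$ of real numbers, let
\[
S_\pi(\zeta)=\sum_{k=0}^{|\pi|-1}\zeta_{\pi,k}^2,\qquad
\tilde c_{ij}(\zeta)=\frac12J_{xy_i}J_{xy_j}\sum_{\pi\in\Pi(y_i,y_j)\cup\Pi(y_j,y_i)}w_{J^x}(\pi)\,\ee^{-S_\pi(\zeta)},
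\]
and let $\mathcal G(\zeta)=g(\tilde c(\zeta))$. Only trails with $w_{J^x}(\pi)>0$ are retained, and these are among the trails in \eqref{eq:step}. By \eqref{eq:weights}, $\tilde c(\zeta)\in[0,1]^3$ for every $\zeta$.

Set $\zeta^F_{\pi,k}=\xi_F(T_{\pi[0,k]}J^x,\pi_k,\pi_{k+1})$, and define $\zeta^1$ in the same way. For the weight $F$, \eqref{eq:twopoint} gives $c=\tilde c(\zeta^F)+O(\eps_r)$ and hence $a(J,x,z)=\mathcal G(\zeta^F)+O(\eps_r)$. The same holds for the weight $1$. Taking square roots,
\begin{equation}\label{eq:xiG}
\xi_F(J,x,z)=\sqrt{\mathcal G(\zeta^F)}+O(\eps_r),\qquad\xi_1(J,x,z)=\sqrt{\mathcal G(\zeta^1)}+O(\eps_r).
\end{equation}

We differentiate along the segment $\zeta=\zeta^1+t(\zeta^F-\zeta^1)$, $0\leq t\leq1$. For a trail $\pi$ between $y_i$ and $y_j$, let
\[
Y_\pi=\sum_{k=0}^{|\pi|-1}\big(\zeta^F_{\pi,k}-\zeta^1_{\pi,k}\big)^2,\qquad
\lambda_\pi=\frac12\,\partial_{ij}g(\tilde c(\zeta))\,J_{xy_i}J_{xy_j}\,w_{J^x}(\pi).
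\]
By \eqref{eq:g}, we have $0\leq\lambda_\pi\leq\frac16\,3^{-|\pi|}$ and $\sum_\pi\lambda_\pi \ee^{-S_\pi}\leq\mathcal G$. Two applications of the Cauchy--Schwarz inequality and the bound $S\ee^{-S}\leq1/\ee$ give
\[
\begin{aligned}
\Big|\frac{d\mathcal G}{dt}\Big|&\leq2\sum_\pi\lambda_\pi \ee^{-S_\pi}\sqrt{S_\pi Y_\pi}
\leq2\Big(\sum_\pi\lambda_\pi \ee^{-S_\pi}\Big)^{1/2}\Big(\sum_\pi\lambda_\pi S_\pi \ee^{-S_\pi}Y_\pi\Big)^{1/2}\\
&\leq2\sqrt{\mathcal G}\,\Big(\frac1{6\ee}\sum_\pi3^{-|\pi|}Y_\pi\Big)^{1/2}.
\end{aligned}
\]
We integrate the derivative of $\sqrt{\mathcal G+\kappa}$ and let $\kappa\downarrow0$. This yields
\[
\Big(\sqrt{\mathcal G(\zeta^F)}-\sqrt{\mathcal G(\zeta^1)}\Big)^2\leq\frac1{6\ee}\sum_\pi3^{-|\pi|}Y_\pi .
\]
For $\tau'=\tau\,\pi[0,k]$, the couplings $T_{\pi[0,k]}J^x$ vanish outside $G_{\tau'}$, and $\pi_k\pi_{k+1}$ is an edge of $G_{\tau'}$. Therefore $Y_\pi\leq\sum_k\Delta(\tau\,\pi[0,k])$. The claim now follows from \eqref{eq:xiG} and the inequality $(u+v)^2\leq1.1\,u^2+11\,v^2$.
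\end{proof}

A supremum over $\tau$ in \eqref{eq:step} would require a bound on the expected length of a loop, which depends on the lattice. We sum over $\tau$ instead. The rest of each loop then becomes a trail that returns to its own past, and Lemma \ref{lm:trails}(c) controls such returns on every graph.

\begin{lm}\label{lm:sum}
We have
\[
\Sigma:=\sum_{\tau\in\mathcal T,\ |\tau|\leq r/4}3^{-|\tau|}\Delta(\tau)\leq\eps_r .
\]
\end{lm}

\begin{proof}
Multiply \eqref{eq:step} by $3^{-|\tau|}$ and sum over $\tau$. By Lemma \ref{lm:trails}(a), the error terms add up to $\eps_r$. To each triple $(\tau,\pi,k)$, where $\tau$ ends at $x$, we associate
\[
\tau'=\tau\,\pi[0,k],\qquad\sigma=(\pi_k,\pi_{k+1},\dots,\pi_{|\pi|},x).
\]
Then $|\tau'|+|\sigma|=|\tau|+|\pi|+2$. Moreover, $\sigma$ is a trail of positive length in $G_{\tau'}$ from the endpoint of $\tau'$ to the set
\[
X(\tau')=\{\tau'_j\,:\,0\leq j<|\tau'|\}.
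\]
Each index $j<|\tau'|$ accounts for two deleted edges at $\tau'_j$. For $j=0$, these are $e_0$ and the first edge of $\tau'$. Hence the vertices of $X(\tau')$ have degree at most two in $G_{\tau'}$, and a vertex that occurs for two such indices is isolated. In particular, the endpoint of $\sigma$ determines $|\tau|$, and so $(\tau',\sigma)$ determines $(\tau,\pi,k)$.

By Lemma \ref{lm:trails}(c) applied to $G_{\tau'}$, we have $\sum_\sigma3^{-|\sigma|}\leq3/2$ for each $\tau'$. Therefore
\[
\Sigma\leq\frac{1.1}{6\ee}\cdot9\cdot\frac32\sum_{\tau'\in\mathcal T}3^{-|\tau'|}\Delta(\tau')+\eps_r .
\]
By Lemma \ref{lm:trails}(a), the trails with $|\tau'|>r/4$ contribute at most $C\theta^{r/4}$. The prefactor equals $1.1\cdot\frac{9}{4\ee}<0.92$. Thus $\Sigma\leq0.92\,\Sigma+\eps_r$.
\end{proof}

\subsection{Proof of Lemma \ref{lm:bond}}

Let $J$ equal $0$ on $e_0$ and $1$ on all other edges. Then $o$ is reduced for $J$, and
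\[
\frac{Z_F(G)}{Z_F(G-e_0)}=1+\frac{Z(J;\Omega_o\cdot\Omega_{o'})}{Z(J)} .
\]
We expand the right-hand side by \eqref{eq:twopoint}, once for the weight $F$ and once for the weight $1$. We have $|\ee^{-S}-\ee^{-S'}|\leq|S-S'|$ for $S,S'\geq0$, and $|\xi_F^2-\xi_1^2|\leq C|\xi_F-\xi_1|$. Hence
\[
\begin{aligned}
\left|\frac{Z_F(G)}{Z_F(G-e_0)}-\frac{Z_1(G)}{Z_1(G-e_0)}\right|
&\leq C\sum_{\pi\in\Pi(o,o')\cap\mathcal T}3^{-|\pi|}\sum_{k=0}^{|\pi|-1}\sqrt{\Delta(\pi[0,k])}+\eps_r\\
&\leq C\sum_{\tau\in\mathcal T,\ |\tau|\leq n}3^{-|\tau|}\sqrt{\Delta(\tau)}+\eps_r\\
&\leq C\sqrt\Sigma+\eps_r .
\end{aligned}
\]
In the second line we summed over the continuations of $\tau=\pi[0,k]$ using Lemma \ref{lm:trails}(b). In the third line we used the Cauchy--Schwarz inequality and Lemma \ref{lm:trails}(a). By Lemma \ref{lm:sum}, the result is at most $\eps_r$. Both ratios on the left are at least $1/C_0$ by \eqref{eq:C0}, so the same bound holds for the difference of their logarithms. \qed

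\end{document}
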